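\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fZ}{\mathfrak Z}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\title[Real-rootedness and total positivity in all Lie types]{On real-rootedness and total positivity for generalized partial flag varieties of all Lie types}
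\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mukhin, Tarasov, and Varchenko proved that a space of polynomials is real if its Wronskian has only real roots. Karp and Purbhoo proved that it is totally nonnegative if these roots are nonpositive. We prove both statements for every partial flag variety $G/P$ of every Lie type, with total positivity in the sense of Lusztig. Thus Lusztig positivity and Pl\"ucker positivity, which differ for most $G/P$, always agree where the Wronskians are real-rooted. The main step extends Eremenko's disconjugacy conjecture to all semisimple groups and proves it there. As an application, the Shapiro--Shapiro conjecture holds for all minuscule flag varieties, including those of types $E_6$ and $E_7$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected semisimple complex group with a pinning, and let $I$ index its simple roots. For $J\subsetneq I$, let $P_J$ be the standard parabolic subgroup, and put $K=I\setminus J$. Lusztig defined the \emph{totally positive} part $(G/P_J)^{>0}$ by a parametrization, and the \emph{totally nonnegative} part $(G/P_J)^{\geq0}$ as its closure \cite{Lus94,Lus98}.

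\medskip
One would like to recognize these sets from Pl\"ucker coordinates. For Grassmannians the signs of the coordinates suffice, but this is exceptional. In type A they suffice only when $K$ consists of consecutive integers \cite{BK23}. Barkley, Boretsky, Eur, and Gao \cite{BBEG} showed that in types $B_n$ ($n\geq3$) and $C_n$ they suffice only when $K=\{k,\dotsc,n\}$. They also verified an example of Chevalier in which Pfaffians fail to detect positivity in type $D_4$. The known tests use further functions, such as the canonical basis of a large representation \cite{Lus98} or certain minors of a skew-symmetric matrix \cite{BCE}.

\medskip
Grassmannians have a second, deeper criterion for positivity, which comes from real Schubert calculus. Identify $\CC^n$ with the polynomials of degree less than $n$.

\begin{thm}\label{thm:typeA}
Let $L\subseteq\CC^n$ be a subspace whose Wronskian has only real roots.
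\begin{enumerate}[label=(\alph*)]
\item \cite{MTV09} The subspace $L$ is real.
\item \cite{KP} If the roots are nonpositive, then $L$ is totally nonnegative.
\item \cite{KP} On a real interval avoiding the roots, every nonzero real element of $L$ has fewer than $\dim L$ zeros.
\end{enumerate}
\end{thm}

Part (a) was the Shapiro--Shapiro conjecture. Part (c) was Eremenko's disconjugacy conjecture \cite{Ere15}, and Karp had shown that it is equivalent to (b) \cite{Kar24}. We extend all three parts to arbitrary $G$.

\medskip
Let $e=\sum_{i\in I}e_i$ be the sum of the raising Chevalley generators. Let $\Delta_i$ be the matrix coefficient of the highest weight vector in the fundamental representation $V_{\varpi_i}$. For $x=gP_J$ and $i\in K$, the $i$-th \emph{Wronskian} of $x$ is the polynomial
\[
\Wr_i(x)(t):=\Delta_i\big(\exp(te)\,g\big),
\]
defined up to a nonzero scalar. Its degree is at most $h_i:=\langle\varpi_i,2\rho^\vee\rangle$, and its coefficients are linear in the coordinates of $x$ in $\PP(V_{\varpi_i})$. In type A, with the basis $t^j/j!$, it is the usual Wronskian of the $i$-dimensional subspace in the flag $x$.

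\begin{maintheorem}\label{thm:main}
Let $x$ be a complex point of $G/P_J$ such that $\Wr_i(x)$ has only real roots for every $i\in K$. Then $x$ is real. Moreover, the following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $x\in(G/P_J)^{>0}$ (resp.\ $x\in(G/P_J)^{\geq0}$), and
\item for every $i\in K$, the $h_i+1$ coefficients of $\Wr_i(x)$ are positive (resp.\ nonnegative), up to a common scalar.
\end{enumerate}
\end{maintheorem}

Pl\"ucker positivity in the sense of \cite{BK23,BBEG} follows from (1), and it rules out roots in $[0,\infty]$. The same holds for positivity of Pfaffians. So on the real-rooted locus these notions agree with Lusztig's, for every $K$.

\medskip
Theorem~\ref{thm:main} rests on a statement about curves in the variety $\cB$ of Borel subgroups. A morphism $\gamma:\PP^1\to\cB$ is a \emph{Frenet curve} if locally $\gamma(t)=g(t)\cdot B_+$ with
\[
g^{-1}g'\in\sum_{i\in I}\phi_i(t)f_i+\mathfrak b_+,
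\]
where no $\phi_i$ vanishes identically. The zeros of the $\phi_i$ are its \emph{ramification points}. In type A, these curves are the curves of osculating flags of spaces of polynomials.

\begin{maintheorem}\label{thm:frenet}
Let $\gamma$ be a Frenet curve, of any Lie type, whose ramification points all lie in $\RR\PP^1$.
\begin{enumerate}[label=(\alph*)]
\item Some translate of $\gamma$ by an element of $G$ is real.
\item If $s\neq t$ lie on an arc of $\RR\PP^1$ containing no ramification point, then $\gamma(s)$ and $\gamma(t)$ are opposite Borel subgroups.
\end{enumerate}
\end{maintheorem}

For a minimal coset representative $w$, let $\Omega_w(t)=\exp(-te)\,\overline{B_-wP_J/P_J}$ be the Schubert variety of codimension $\ell(w)$ attached to the osculating flag at $t$. Put $d_i(w)=\langle\varpi_i-w\varpi_i,\rho^\vee\rangle$.

\begin{maincor}\label{cor:schubert}
Let $t_1,\dotsc,t_r$ be distinct real numbers, and suppose that $\sum_a d_i(w_a)=h_i$ for all $i\in K$. Then every point of $\bigcap_a\Omega_{w_a}(t_a)$ is real, and it is totally positive if all $t_a<0$. If $G/P_J$ is minuscule, the hypothesis says only that the codimensions add up to $\dim G/P_J$. If in addition each $\Omega_{w_a}$ is a divisor, the intersection is transverse.
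\end{maincor}

For instance, the divisor problems on the Cayley plane and the Freudenthal variety have $78$ and $13110$ distinct real solutions. In simply-laced types, the hypothesis is the numerical condition for Levi-movability of Belkale and Kumar \cite{BK06}. Some hypothesis is needed, since reality fails for general Schubert problems on $G/P$ \cite{Sot10}.

\medskip
In our proof, a point of $G/P_J$ determines a Frenet curve for the Levi subgroup, ramified only at roots of the Wronskians. This reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:frenet}. A Frenet curve is a joint eigenvalue of a Gaudin model. We show that $\gamma(0)$ and $\gamma(\infty)$ are opposite as soon as this eigenvalue deforms to first order when Verma modules are placed at $0$ and $\infty$. The deformation comes from an operator that commutes with the model. Its invertibility (Proposition~\ref{prop:key}) is the heart of the paper, and follows by reflecting an alcove path in its midpoint.

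\subsection*{Previous works}
Theorem~\ref{thm:typeA}(a) for $\dim L=2$ is due to Eremenko and Gabrielov \cite{EG02}. Purbhoo proved the Shapiro--Shapiro conjecture for orthogonal Grassmannians \cite{Pur10}, and self-dual spaces of polynomials are treated in \cite{LMV17,Lu18}. The proof in \cite{KP} uses the group algebra of the symmetric group. Ours does not use \cite{KP}, so it also gives a new proof in type A.

In types B and C, Theorem~\ref{thm:frenet}(b) can be reduced to type A through the compatible pinnings of \cite{BBEG}. No such pinning of $\operatorname{SO}_{2n}\subset\operatorname{SL}_{2n}$ exists \cite{BBEG}. To our knowledge, Theorem~\ref{thm:frenet}(b) is new in types D, E, and F, and Theorem~\ref{thm:main} and Corollary~\ref{cor:schubert} are new in this generality. Theorem~\ref{thm:frenet}(a) is not new in substance: it follows directly from Rybnikov's theorem \cite{Ryb20}.

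Several tools are borrowed. The operators of Section~\ref{sect:alcoves} specialize the dynamical difference operators of Tarasov--Varchenko and Etingof--Varchenko \cite{TV00,EV02}. Their relation to extremal projectors is known; see \cite{Kho04}. The idea of looking for a positive operator attached to two points came from the Hecke operators of \cite{EFK}. Restriction of Borel subgroups to a Levi factor goes back to Borel and Tits, and has recently been applied to total positivity in \cite{BKX}. That the Wronskians determine a complete flag is familiar from the Bethe ansatz \cite{MV04,Fre05}.

\subsection*{Organization}
Section~\ref{sect:pinning} fixes conventions and treats complete flags. Section~\ref{sect:levi} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:frenet}. Section~\ref{sect:alcoves} proves the invertibility statement by finite-dimensional linear algebra, and Section~\ref{sect:opers} uses it to prove Theorem~\ref{thm:frenet}. Section~\ref{sect:examples} proves Corollary~\ref{cor:schubert} and returns to the examples of \cite{BBEG}.

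\section{Pinnings and Wronskians}\label{sect:pinning}

\subsection{Generalities and notations}
We write the pinning as $(T,B_+,B_-,\{e_i\},\{f_i\})$, and $U_\pm$ for the unipotent radicals. The word ``real'' refers to the split real form determined by the pinning. We write $g\cdot B$ for conjugation, and identify $G/B_+$ with $\cB$. Put $X=G/P_J$.

The set $U_+^{>0}$ consists of the products $\exp(a_1e_{i_1})\dotsm\exp(a_Ne_{i_N})$ along a reduced word for $w_0$, with all $a_j>0$. The set $U_-^{>0}$ is defined likewise, and $G^{>0}=U_-^{>0}T^{>0}U_+^{>0}$. Then $\cB^{>0}=U_-^{>0}\cdot B_+$, and $X^{>0}$ is its image in $X$.

With $f=\sum_ih_if_i$, the triple $(e,2\rho^\vee,f)$ spans a principal $\mathfrak{sl}_2$. Put $g_\tau=\exp(\tau(e+f))$. We use the following facts from \cite[\S\S5, 8]{Lus94} and \cite{Lus98}.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The set $\cB^{>0}$ equals $U_+^{>0}\cdot B_-$. It is a connected component of the set of real Borel subgroups opposite to both $B_+$ and $B_-$.
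\item\label{L2} We have $\exp(e)\in U_+^{>0}$, and $g_\tau\in G^{>0}$ for $\tau>0$.
\item\label{L3} The set $X^{\geq0}$ is $T^{>0}$-stable and contains the $T$-fixed points, and $G^{>0}X^{\geq0}\subseteq X^{>0}$.
\end{enumerate}

\subsection{The osculating curve}
Let $\Gamma(t)=\exp(-te)\cdot B_-$, so that $\Gamma(0)=B_-$ and $\Gamma(\infty)=B_+$. This is an orbit of the principal $\operatorname{SL}_2$, and it is a Frenet curve without ramification. Here we note that conjugating by $w_0$ allows one to replace $(B_+,f_i)$ by $(B_-,e_i)$ in the definition of a Frenet curve.

We regard $\Wr_i(x)$ as a binary form of degree $h_i$. So $\infty$ is a root when the degree drops, and $\Wr_i$ is equivariant for the principal $\operatorname{SL}_2$. A \emph{root of $x$} is a root in $\PP^1$ of some $\Wr_i(x)$ with $i\in K$. A point $t$ is not a root of $x$ exactly when $x$ lies in the open $\Gamma(t)$-orbit.

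A computation in $\operatorname{SL}_2$ gives
\begin{equation}\label{eq:flow}
g_\tau^{-1}\cdot\Gamma(t)=\Gamma\Big(\frac{t+\tanh\tau}{1+t\tanh\tau}\Big).
\end{equation}
For $\tau>0$, this M\"obius transformation maps $[0,\infty]$ onto $[\tanh\tau,\coth\tau]$.

\begin{lem}\label{lem:roots}
We have the following.
\begin{enumerate}[label=(\alph*)]
\item A point of $X^{\geq0}$ has no root in $(0,\infty)$. A point of $X^{>0}$ has no root in $[0,\infty]$.
\item If $x\in B_-wP_J/P_J$, then $\Wr_i(x)$ vanishes at $0$ to order exactly $d_i(w)$. In particular, no Wronskian is identically zero.
\end{enumerate}
\end{lem}

\begin{proof}
By \ref{L1}, neither $0$ nor $\infty$ is a root of a point of $X^{>0}$. If $x\in X^{\geq0}$, then $g_1x\in X^{>0}$, so $\tanh1$ is not a root of $x$. The elements $s^{\rho^\vee}$ with $s>0$ preserve $X^{\geq0}$ and rescale the roots. This proves (a).

For (b), write $x=u\dot wP_J$ with $u\in U_-$. Since $\exp(te)=t^{\rho^\vee}\exp(e)\,t^{-\rho^\vee}$, we have
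\[
\Wr_i(x)(t)=t^{d_i(w)}\,\Delta_i\big(\exp(e)\,t^{-\rho^\vee}u\,t^{\rho^\vee}\dot w\big).
\]
As $t\to0$, the second factor tends to $\Delta_i(\exp(e)\dot w)$. This is nonzero by (a) applied to $\dot wP_J$.
\end{proof}

The next lemma is due to Karp in type A \cite{Kar24}. The proof uses the flow of \cite{GKL19}.

\begin{lem}\label{lem:complete}
A real Borel subgroup $B$ that is opposite to $\Gamma(t)$ for all $t\in[0,\infty]$ lies in $\cB^{>0}$.
\end{lem}

\begin{proof}
By \eqref{eq:flow}, the subgroup $g_\tau\cdot B$ is opposite to $\Gamma(0)$ and $\Gamma(\infty)$ for all $\tau\geq0$. The flow $g_\tau$ is conjugate to $\exp(2\tau\rho^\vee)$ in the principal $\operatorname{SL}_2$. It therefore contracts the Borel subgroups opposite to $\Gamma(1)$ to the point $\Gamma(-1)=\exp(e)\cdot B_-$. This point lies in $\cB^{>0}$ by \ref{L1} and \ref{L2}. So $B$ lies in the same connected component.
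\end{proof}

\section{Levi curves and the proof of Theorem~\ref{thm:main}}\label{sect:levi}

In this section we assume Theorem~\ref{thm:frenet}. Let $L$ be the standard Levi subgroup of $P_J$, with Borel subgroups $B_\pm^L$. Fix $x=gP_J$.

If $t$ is not a root of $x$, then $g^{-1}\cdot\Gamma(t)=p(t)\cdot B_-$ for some $p(t)\in P_J$, unique modulo $B_-^L$. Let $l(t)$ be the image of $p(t)$ in $L$, and put
\[
\gamma(t):=l(t)\cdot B_-^L.
\]
This extends to a morphism from $\PP^1$ to the flag variety of $L$. Replacing $g$ by $gl$ with $l\in L$ translates $\gamma$ by $l^{-1}$.

\begin{lem}\label{lem:levi}
The curve $\gamma$ is a Frenet curve for $L$, ramified only at roots of $x$. If $t$ is not a root of $x$, then $\Gamma(t)$ is opposite to $g\cdot B_+$ if and only if $\gamma(t)$ is opposite to $B_+^L$.
\end{lem}

\begin{proof}
Since $\Gamma$ is an unramified Frenet curve, we have $p^{-1}p'\in\sum_{i\in I}\phi_ie_i+\mathfrak b_-$ with all $\phi_i$ nonvanishing. Projecting to the Lie algebra of $L$ gives $l^{-1}l'\in\sum_{j\in J}\phi_je_j+\mathfrak b_-^L$. For the second claim, $p(t)\in B_+B_-$ if and only if $l(t)\in B_+^LB_-^L$.
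\end{proof}

\begin{prop}\label{prop:real}
Suppose that all roots of $x$ lie in $\RR\PP^1$, and let $t_0\in\RR\PP^1$ not be a root. Then $g$ can be chosen so that $\gamma(t_0)=B_+^L$ and $g\cdot B_+$ is real.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:frenet}(a), we may choose $g$ so that $\gamma$ is real. Translating by a real element of $L$, we may also assume $\gamma(t_0)=B_+^L$.

By Lemma~\ref{lem:roots}(b) for complete flags, there is a real interval on which we have a Gauss decomposition
\[
\exp(te)\,g=u_-(t)\,h(t)\,u_+(t).
\]
There $g^{-1}\cdot\Gamma(t)=u_+(t)^{-1}\cdot B_-$ and $\Wr_i(x)=h^{\varpi_i}$. Differentiating the decomposition and taking the component in $\mathfrak u_+$ gives
\begin{equation}\label{eq:gauss}
u_+'u_+^{-1}=\sum_{i\in I}h^{-\alpha_i}e_i.
\end{equation}

The image of $u_+$ in $L$ is determined by $\gamma$, so it is real. Hence $h^{\alpha_j}$ is real for $j\in J$. For $i\in K$, the polynomial $h^{\varpi_i}$ has real roots, so its logarithmic derivative is real. The $\alpha_j$ with $j\in J$ and the $\varpi_i$ with $i\in K$ form a basis of the weight space. Thus $h^{-1}h'$ is real.

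Now multiply $g$ on the right by an element of $B_+$, which does not change $g\cdot B_+$. We can arrange in this way that $h$ is real and that $u_+=1$ at one point of the interval. Then $u_+$ is real by \eqref{eq:gauss}, so $g^{-1}\cdot\Gamma(t)$ is real on the interval.

It follows that $\bar gg^{-1}$ fixes every $\Gamma(t)$. An element fixing $\Gamma(0)$, $\Gamma(\infty)$, and $\Gamma(-1)$ lies in $T$ and commutes with $e$, so it is central. Hence $g\cdot B_+$ is real.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The point $x$ is real by Proposition~\ref{prop:real}. For real-rooted Wronskians, condition (2) says that $x$ has no root in $[0,\infty]$ (resp.\ in $(0,\infty)$). So (1)$\implies$(2) is Lemma~\ref{lem:roots}(a).

Suppose that $x$ has no root in $[0,\infty]$. Choose $t_0<0$ such that $[t_0,\infty]$ contains no root, and choose $g$ as in Proposition~\ref{prop:real}. By Theorem~\ref{thm:frenet}(b), the subgroup $\gamma(t)$ is opposite to $\gamma(t_0)=B_+^L$ for all $t\in[0,\infty]$. By Lemma~\ref{lem:levi}, the real Borel subgroup $g\cdot B_+$ is then opposite to $\Gamma(t)$ for all such $t$. It is totally positive by Lemma~\ref{lem:complete}, so $x\in X^{>0}$.

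Suppose that $x$ has no root in $(0,\infty)$. For $\tau>0$, the roots of $g_\tau x$ are real and avoid $[0,\infty]$, by \eqref{eq:flow}. So $g_\tau x\in X^{>0}$, and letting $\tau\to0$ gives $x\in X^{\geq0}$.
\end{proof}

\section{Alcoves and positive operators}\label{sect:alcoves}

In this section, roots and weights refer to an auxiliary Lie algebra $\fs$. It will later be the Langlands dual of $\mathfrak g$.

\begin{setup}\label{setup}
Let $\fs$ be a simple Lie algebra with Cartan subalgebra $\mathfrak h$, positive roots $\Phi^+$, and highest root $\vartheta$. Fix $\mathfrak{sl}_2$-triples $(e_\beta,\beta^\vee,f_\beta)$ for $\beta\in\Phi^+$.

Let $V=V_1\otimes\dotsb\otimes V_n$ be a tensor product of finite-dimensional $\fs$-modules, each with an inner product for which $e_\beta^*=f_\beta$. Let $V[0]$ be the zero weight space and $V^\fs$ the space of invariants. Fix real numbers $z_1,\dotsc,z_n>0$, and let $y\,t^m\in\fs[t^{\pm1}]$ act on $V$ by $\sum_az_a^my^{(a)}$. For $\xi\in\mathfrak h_\RR$, put
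\[
z^\xi:=\exp\Big(\sum_a\log(z_a)\,\xi^{(a)}\Big).
\]
This operator is positive definite. If $\beta(\xi)=m$ is an integer, it conjugates $e_\beta$ to $e_\beta t^m$ and $f_\beta$ to $f_\beta t^{-m}$.
\end{setup}

\subsection{Operators attached to walls}
For $\beta\in\Phi^+$, define an operator on $V[0]$ by
\begin{equation}\label{eq:p}
p_\beta(x):=\sum_{r\geq0}\frac{(-1)^r}{r!\,(x+1)\dotsm(x+r)}\,f_\beta^re_\beta^r.
\end{equation}
It is self-adjoint for $x>0$, and it fixes $V^\fs$. By the Chu--Vandermonde identity, it acts by $\prod_{j=1}^k\frac{x-j}{x+j}$ on the zero weight vector of a $(2k+1)$-dimensional $\mathfrak{sl}_2$-submodule.

A \emph{wall} is a hyperplane $H=\{\beta=m\}\subset\mathfrak h_\RR$ with $\beta\in\Phi^+$ and $m\in\ZZ$. We put
\[
p_H(x):=z^\xi p_\beta(x)z^{-\xi}\quad\text{for any }\xi\in H,\qquad\text{and}\qquad p_H:=p_H(\rho(\beta^\vee)).
\]
Then $p_H^*=p_{-H}$, and $p_{H+\omega}=z^\omega p_Hz^{-\omega}$ for every integral coweight $\omega$.

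For $\xi\in\mathfrak h_\RR$, let $\Phi_\xi^+=\{\beta\in\Phi^+:\beta(\xi)\in\ZZ\}$. A \emph{slope order} on $\Phi_\xi^+$ lists the roots by increasing slope $\ell(\beta)/\operatorname{ht}(\beta)$, where $\ell$ is a generic linear functional. Slope orders are convex, and the reverse of a slope order is a slope order.

\begin{lem}\label{lem:projector}
The product of the $p_\beta(\rho(\beta^\vee))$ over $\beta\in\Phi_\xi^+$ is the same in all slope orders. It is a positive semidefinite operator $\Pi_\xi$. The operator $\Pi_0$ is the orthogonal projection onto $V^\fs$.
\end{lem}

\begin{proof}
Let $\mathfrak k\supseteq\mathfrak h$ be the reductive subalgebra with positive roots $\Phi_\xi^+$. The weight $\nu=\rho-\rho_{\mathfrak k}$ is dominant integral for $\mathfrak k$. Let $E$ be the irreducible $\mathfrak k$-module with a unit highest weight vector $v_\nu$ of this weight. Let $\Pi$ be the orthogonal projection of the weight space $(E\otimes V)[\nu]$ onto its singular vectors. By the theorem of Asherova, Smirnov, and Tolstoy \cite{AST79}, $\Pi$ is the product, in any convex order, of the series \eqref{eq:p} acting on $E\otimes V$ with $x=(\nu+\rho_{\mathfrak k})(\beta^\vee)=\rho(\beta^\vee)$.

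Let $\iota(v)=v_\nu\otimes v$. We claim that our product equals $\iota^*\Pi\iota$. This implies the lemma, since $E$ is trivial when $\xi=0$.

Apply the factors in a slope order $\beta_1,\dotsc,\beta_N$. Let $F_0=0$. For $j\geq1$, let $F_j\subset E$ be the sum of the weight spaces $E[\mu]$ such that $\mu\neq\nu$ and the slope of $\nu-\mu$ is at most that of $\beta_j$. The $j$-th factor changes weights in $E$ by multiples of $\beta_j$, so it maps $F_{j-1}\otimes V$ into $F_j\otimes V$. Modulo $F_j\otimes V$, it sends $v_\nu\otimes v$ to $v_\nu\otimes p_{\beta_j}(\rho(\beta_j^\vee))v$. As $\iota^*$ kills $F_N\otimes V$, the claim follows.
\end{proof}

\subsection{Operators attached to galleries}
For alcoves $\cC$ and $\cC'$, write $\cC\preceq\cC'$ if $\lfloor\beta(\cC)\rfloor\leq\lfloor\beta(\cC')\rfloor$ for all $\beta\in\Phi^+$. In this case, choose a minimal gallery from $\cC$ to $\cC'$. If it crosses the walls $H_1,\dotsc,H_r$ in this order, put
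\[
A(\cC,\cC'):=p_{H_1}\dotsm p_{H_r}.
\]
For $\xi\in\mathfrak h_\RR$, let $\xi_\pm$ be the alcove containing $\xi\pm\epsilon\rho^\vee$ for small $\epsilon>0$. Note that $\lfloor\beta(\xi_+)\rfloor=\lfloor\beta(\xi)\rfloor$.

\begin{lem}\label{lem:gallery}
The operator $A(\cC,\cC')$ does not depend on the gallery. For $\cC\preceq\cC'\preceq\cC''$ and an integral coweight $\omega$, we have
\begin{align*}
A(\cC,\cC'')&=A(\cC,\cC')A(\cC',\cC''), & A(\cC+\omega,\cC'+\omega)&=z^\omega A(\cC,\cC')z^{-\omega},\\
A(\cC,\cC')^*&=A(-\cC',-\cC), & A(\xi_-,\xi_+)&=z^\xi\,\Pi_\xi\,z^{-\xi}.
\end{align*}
\end{lem}

\begin{proof}
Two minimal galleries differ by braid moves. Each move exchanges the two galleries from $\xi_-$ to $\xi_+$, where $\xi$ is a generic point of a face of codimension two. These galleries cross the walls through $\xi$ in the two slope orders, so Lemma~\ref{lem:projector} gives independence.

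The first three identities then follow from the definitions. For the last, a generic segment parallel to $\rho^\vee$ and close to $\xi$ crosses the walls through $\xi$ in a slope order.
\end{proof}

For a dominant integral coweight $\omega$, put $D_\omega:=A(0_-,\omega_-)\,z^\omega$.

\begin{prop}\label{prop:key}
There is a regular dominant $\omega$ in the coroot lattice such that $D_\omega$ maps $V[0]$ into $V^\fs$ and is invertible on $V^\fs$.
\end{prop}

\begin{proof}
For dominant $\xi\in\mathfrak h_\RR$, put $S(\xi)=A(0_-,\xi_+)=\Pi_0A(0_+,\xi_+)$. Its image lies in $V^\fs$. Call $\xi$ \emph{good} if its image is all of $V^\fs$. We make four observations.

\smallskip
\noindent\textbf{(i)} \emph{If $\xi$ is good and $\eta$ is dominant with $\eta_+\preceq\xi_+$, then $\eta$ is good.} Indeed, $S(\xi)=S(\eta)A(\eta_+,\xi_+)$.

\smallskip
\noindent\textbf{(ii)} \emph{Sums of good integral coweights are good.} For a dominant integral $\omega$, put $Q_\omega=S(\omega)z^\omega$. Lemma~\ref{lem:gallery} gives $Q_\omega=D_\omega\Pi_0=\Pi_0Q_\omega$. So $\omega$ is good exactly when $D_\omega$ is invertible on $V^\fs$. The same lemma gives $Q_\omega Q_{\omega'}=D_\omega Q_{\omega'}=Q_{\omega+\omega'}$.

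\smallskip
\noindent\textbf{(iii)} \emph{A dominant integral $\omega$ is good if $\xi=\omega/2$ is good.} Put $R=A(0_-,\xi_-)z^\xi$. Since $\xi-\omega=-\xi$, Lemma~\ref{lem:gallery} gives
\[
A(\xi_+,\omega_+)=z^\omega A\big((-\xi)_+,0_+\big)z^{-\omega}=z^\omega A(0_-,\xi_-)^*z^{-\omega}.
\]
Splitting a gallery from $0_-$ to $\omega_+$ at $\xi_-$ and $\xi_+$, we obtain
\[
Q_\omega=R\,\Pi_\xi\,R^*\qquad\text{and}\qquad S(\xi)=R\,\Pi_\xi\,z^{-\xi}.
\]
Because $\Pi_\xi$ is positive semidefinite, these two operators have the same image.

\smallskip
\noindent\textbf{(iv)} \emph{The coweight $\vartheta^\vee$ is good.} Let $\xi=\vartheta^\vee/2$. Every positive root $\beta\neq\vartheta$ has $\beta(\vartheta^\vee)\in\{0,1\}$. So the only wall separating $0_+$ from $\xi_+$ is $\{\vartheta=1\}$, and $S(\xi)=\Pi_0z^\xi p_\vartheta(\rho(\vartheta^\vee))z^{-\xi}$. For nonzero $v\in V^\fs$, we get
\[
\langle S(\xi)z^\xi v,v\rangle=\langle z^\xi v,v\rangle>0.
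\]
Hence $\xi$ is good, and (iii) applies.

\smallskip
Now let $\omega\neq0$ be a good integral coweight that is not regular. The simple roots vanishing on $\omega$ form a proper subdiagram. A connected component of it is not of type $E_8$, $F_4$, or $G_2$, so it has a node $j$ with coefficient $1$ in its highest root. Let $\omega_j$ be the fundamental coweight of $\fs$ at this node.

A positive root $\beta$ with $\beta(\omega)=0$ has $\beta(\omega_j)\leq1$. Therefore $(\omega_j/2)_+\preceq(N\omega)_+$ for large $N$. By (ii), (i), and (iii), the coweight $\omega_j$ is good, and hence so is $\omega+\omega_j$.

Starting from (iv) and repeating this step, we reach a regular good coweight. A multiple $\omega$ of it lies in the coroot lattice. By regularity $0_+\preceq\omega_-$, so $D_\omega=\Pi_0A(0_+,\omega_-)z^\omega$ has image in $V^\fs$.
\end{proof}

\begin{rem}
For a minuscule coweight one has $Q_\omega=\Pi_0z^\omega\Pi_0$, which is visibly positive definite on $V^\fs$. In type A nothing more is needed.
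\end{rem}

\section{Opers and the proof of Theorem~\ref{thm:frenet}}\label{sect:opers}

The variety $\cB$ is a product over the simple factors of $G$. So in this section we take $G$ simple and adjoint. Let $\gamma$ be as in Theorem~\ref{thm:frenet}. After a real M\"obius transformation, we may assume that the two points in (b) are $0$ and $\infty$, and that the ramification points are $z_1,\dotsc,z_n>0$.

\subsection{Opers}
We follow \cite{Fre07}. Put $\bar f=\sum_if_i$, and let $\mathfrak g_d$ be the part of $\mathfrak g$ of height $d$. An \emph{oper} is a $B_+$-gauge class of connections $\partial_t+\sum_i\phi_if_i+v$, with the $\phi_i$ invertible and $v$ valued in $\mathfrak b_+$. It has a unique \emph{canonical form}
\[
\partial_t+\bar f+\sum_kv_k(t)\,q_k,
\]
where the $q_k\in\mathfrak g_{m_k}$ are fixed real elements and the $m_k\geq1$ are the exponents.

Let $t$ be a local coordinate at a point. For a dominant coweight $\lambda$, an oper is \emph{$\lambda$-regular} there if it has a representative $\partial_t+\sum_it^{\alpha_i(\lambda)}f_i+v$ with $v\in\mathfrak b_+[[t]]$. For $\nu\in\mathfrak t$, we say that it has \emph{type $\nu$} there if each $v_k$ has a pole of order at most $m_k+1$, and the coefficient of $t^{-m_k-1}$ in $v_k$ is the same as for $\partial_t+\bar f-\nu/t$. In the usual terms, the two opers have regular singularities with the same residue. Adding an element of $\mathfrak b_+[[t]]$ to $\partial_t+\bar f-\nu/t$ does not change its type.

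Choose a rational lift $g:\PP^1\dashrightarrow G$ of $\gamma$ such that $\nabla=\partial_t+g^{-1}g'$ is in canonical form. The oper $\nabla$ is $\lambda_a$-regular at $z_a$, where $\alpha_i(\lambda_a)$ is the order of $\phi_i$ at $z_a$. It is regular at all other points of $\PP^1$.

\subsection{The Gaudin model}
Let $\fs$ be the Langlands dual of $\mathfrak g$. Its weights are elements of $\mathfrak t$, and $\rho$ now denotes its Weyl vector. At each point $p\in\{0,\infty,z_1,\dotsc,z_n\}$, consider the affine Lie algebra of $\fs$ at the critical level. By the theorem of Feigin and Frenkel, the center $\fZ_p$ of its completed enveloping algebra is the algebra of functions on opers on the punctured disc at $p$ \cite{Fre07}. This identification is defined over $\RR$. Put $\fZ=\bigotimes_p\fZ_p$.

Given a smooth module at each point, a \emph{block} is a linear functional on their tensor product that is invariant under the $\fs$-valued functions regular away from these points. The algebra $\fZ$ acts on blocks, functorially in the modules.

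At $z_a$ we always place the module induced from the irreducible $\fs$-module $V_{\lambda_a}$. Let $V=\bigotimes_aV_{\lambda_a}^*$, as in Setup~\ref{setup}. For $\theta=\rho+\nu$, we place at $0$ the module induced from the Verma module with highest weight $\nu$. At $\infty$ we place the module induced from the opposite Verma module with lowest weight $-\nu$.

Restriction to the two generating vectors identifies the space of these blocks with $V[0]$. So each $\varphi\in\fZ$ gives an operator $\varphi_\theta$ on $V[0]$, which depends polynomially on $\theta$. For $\theta=\rho$, the modules at $0$ and $\infty$ surject onto vacuum modules. The blocks that factor through them form the $\fZ$-stable subspace $V^\fs$, on which $\fZ$ acts by the usual Gaudin algebra \cite{FFR94}.

We use the following known results.
\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} \cite{Fre07,FG10} The center acts on the module induced from $V_\lambda$ through the functions on the scheme of $\lambda$-regular opers. It acts on the module induced from the Verma module of highest weight $\nu$ through the functions on opers of type $\nu$. In particular, our modules at $0$ and $\infty$ have types $\nu$ and $-w_0\nu$.
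\item\label{O2} \cite{Fre05,FFT10} The action of $\fZ$ on these blocks factors through the functions on the scheme of opers on $\PP^1\setminus\{0,\infty,z_1,\dotsc,z_n\}$.
\item\label{O3} \cite{Ryb20} Every oper on $\PP^1$ that is $\lambda_a$-regular at each $z_a$ and regular elsewhere is a joint eigenvalue of $\fZ$ on $V^\fs$.
\item\label{O4} \cite{Lu18}, see also \cite{FFR10} The Gaudin algebra is symmetric for the Shapovalov form. Since the $z_a$ are real, real functions on opers therefore act on $V^\fs$ by self-adjoint operators.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:frenet}(a)]
By \ref{O3} and \ref{O4}, every real function takes a real value at $\nabla$. So $g^{-1}g'$ is real. Then $g(t_1)^{-1}g$ is real for any generic real $t_1$.
\end{proof}

\subsection{Splitting off the invariants}
The next lemma is the critical-level form of the compatibility of dynamical difference operators with the Knizhnik--Zamolodchikov equations \cite{TV00,EV02}. We need it for all of $\fZ$, so we include a proof.

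\begin{lem}\label{lem:commute}
Let $\omega$ be a dominant element of the coroot lattice of $\fs$. Then $D_\omega$ commutes with $\varphi_\rho$ for every $\varphi\in\fZ$.
\end{lem}

\begin{proof}
The alcove $0_-$ has the walls $H_i=\{\alpha_i=0\}$ and $H_0=\{\vartheta=-1\}$, where the $\alpha_i$ are now the simple roots of $\fs$. Put $\alpha_0=-\vartheta$, so that each $\alpha_i$ increases as one leaves $0_-$ through $H_i$. The $\mathfrak{sl}_2$ attached to $H_i$ is the one attached to the $i$-th simple root of the affine Lie algebra. Let $\mathfrak l_i$ be its sum with the affine Cartan subalgebra.

The affine Weyl group acts on $V[0]$, with translation by $\omega$ acting as $z^\omega$. The reflection $\sigma_i$ in $H_i$ acts by $(-1)^k$ on the zero weight vector of a $(2k+1)$-dimensional $\mathfrak l_i$-submodule. Let $s_i$ be the linear part of $\sigma_i$. We claim that
\begin{equation}\label{eq:intertwine}
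\varphi_\theta\,b_i(\theta)=b_i(\theta)\,\varphi_{s_i\theta},\qquad\text{where }b_i(\theta):=p_{H_i}\big(\theta(\alpha_i^\vee)\big)\,\sigma_i.
\end{equation}
Both sides are rational in $\theta$. So we may assume that $N=\theta(\alpha_i^\vee)$ is a large positive integer.

Let $M$ and $M'$ be highest weight $\mathfrak l_i$-modules. Place at $0$ the module induced from $M$ through the minimal parahoric subalgebra of the node $i$. Place at $\infty$ the module induced from the restricted dual of $M'$ through the opposite parahoric subalgebra. The loop algebra is the direct sum of its $\mathfrak l_i$-part and the two nilradicals, so the space of blocks is $\Hom_{\mathfrak l_i}(M,M'\otimes V)$. Thus $\fZ$ acts on this space, naturally in $M$ and $M'$.

Let $M_\theta$ be the Verma module of $\mathfrak l_i$ with highest weight $\theta-\rho$, at the critical level. The simple coroot of $\mathfrak l_i$ acts on its highest weight vector by $N-1$. For $i=0$ this uses that the level is critical. Hence $M_{s_i\theta}$ is a submodule of $M_\theta$.

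The \emph{expectation value} of $\Psi\in\Hom_{\mathfrak l_i}(M_\theta,M_\theta\otimes V)$ is its matrix coefficient in $V[0]$ between highest weight vectors. Taking it is the same as restricting the block to the generating vectors, so this intertwines the action of $\varphi$ with $\varphi_\theta$. The same holds for $s_i\theta$.

We now use the rank one computation of \cite{EV02}. For large $N$, each $v\in V[0]$ is the expectation value of a unique $\Psi$. This $\Psi$ maps $M_{s_i\theta}$ into $M_{s_i\theta}\otimes V$. If $v$ lies in a $(2k+1)$-dimensional submodule, the restricted map has expectation value
\[
(-1)^k\prod_{j=1}^k\frac{N+j}{N-j}\;v=b_i(\theta)^{-1}v.
\]
Restriction commutes with $\fZ$ by naturality. This proves \eqref{eq:intertwine}.

Finally, write translation by $\omega$ as a reduced word $\sigma_{i_1}\dotsm\sigma_{i_r}$. The word describes a minimal gallery from $0_-$ to $\omega_-$. Since $\omega$ is dominant, each root $s_{i_1}\dotsm s_{i_{j-1}}\alpha_{i_j}$ is positive. So every factor of
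\[
b_{i_1}(\rho)\,b_{i_2}(s_{i_1}\rho)\dotsm b_{i_r}(s_{i_{r-1}}\dotsm s_{i_1}\rho)
\]
is defined. Moving the reflections to the right shows that this product is $A(0_-,\omega_-)z^\omega=D_\omega$. A translation has trivial linear part, so \eqref{eq:intertwine} gives the lemma.
\end{proof}

\begin{prop}\label{prop:deform}
Let $\nu\in\mathfrak t$. There is an oper $\nabla+\epsilon\eta$ on $\PP^1\setminus\{0,\infty,z_1,\dotsc,z_n\}$, defined over $\CC[\epsilon]/(\epsilon^2)$, that is $\lambda_a$-regular at each $z_a$, has type $\epsilon\nu$ at $0$, and has type $-\epsilon w_0\nu$ at $\infty$.
\end{prop}

\begin{proof}
Take $\omega$ as in Proposition~\ref{prop:key}. Then $V[0]=V^\fs\oplus\ker D_\omega$. By Lemma~\ref{lem:commute}, both summands are stable under all $\varphi_\rho$.

These operators are simultaneously diagonalizable on $V^\fs$ by \ref{O4}, and $\nabla$ is a joint eigenvalue by \ref{O3}. Hence there are a joint eigenvector $v\in V[0]$ and a joint eigenvector $\tilde v\in V[0]^*$, both with eigenvalue $\nabla$, such that $\tilde v(v)=1$. Define
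\[
\chi(\varphi):=\tilde v\big(\varphi_{\rho+\epsilon\nu}\,v\big)\in\CC[\epsilon]/(\epsilon^2).
\]
Expanding $\varphi_{\rho+\epsilon\nu}\psi_{\rho+\epsilon\nu}$ to first order shows that $\chi(\varphi\psi)=\chi(\varphi)\chi(\psi)$.

The character $\chi$ kills every element that acts by zero for all $\theta$. If an element acts by a scalar $c(\theta)$ for all $\theta$, then $\chi$ sends it to $c(\rho+\epsilon\nu)$. By \ref{O1} and \ref{O2}, $\chi$ is therefore an oper with the stated properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:frenet}(b)}
To a deformation $\nabla+\epsilon\eta$ we attach the $\mathfrak g$-valued one-form $\Ad(g)\eta\,dt$. A gauge transformation $1+\epsilon y$ changes this form by $\pm d(\Ad(g)y)$. So its residues can be computed in any local gauge.

\begin{lem}\label{lem:residue}
Let $p$ be an unramified point, and write $\gamma(p)=g_p\cdot B_+$. If the deformation has type $\epsilon\nu$ at $p$, then the residue at $p$ lies in $\Ad(g_p)(-\nu+\mathfrak u_+)$.
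\end{lem}

\begin{proof}
Use a local coordinate $t$ at $p$ and the canonical form in this coordinate. After a translation we may assume $g(0)=g_p=1$.

The particular deformation $\nabla-\epsilon\nu/t$ has type $\epsilon\nu$, and its residue is $-\nu$. In canonical form, any other deformation of this type differs from it by $\epsilon\eta_1$, with
\[
\eta_1\in\bigoplus_{d\geq1}t^{-d}\,\mathfrak g_d[[t]].
\]
Since $g^{-1}g'\in\bar f+\mathfrak b_+[[t]]$, the coefficient of $t^r$ in $\Ad(g)$ lowers heights by at most $r$. For a term in $t^{-d}\mathfrak g_d[[t]]$, only $r\leq d-1$ contributes to the residue. So the residue of $\Ad(g)\eta_1\,dt$ lies in $\mathfrak u_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frenet}(b)]
Take a regular $\nu\in\mathfrak t$ and the deformation from Proposition~\ref{prop:deform}. The form $\Ad(g)\eta\,dt$ is rational, with poles only at $0$, $\infty$, and the $z_a$.

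Near $z_a$, the deformed oper has a representative with regular coefficients. In that gauge both $g$ and $\eta$ are regular, so the residue at $z_a$ is zero. By the residue theorem, the residues at $\infty$ and $0$ are $\zeta$ and $-\zeta$ for some $\zeta\in\mathfrak g$.

By the Bruhat decomposition, we may write $\gamma(0)=g_0\cdot B_+$ and $\gamma(\infty)=g_0\dot w\cdot B_+$ for some $w$ in the Weyl group. Lemma~\ref{lem:residue} gives
\[
\Ad(g_0)^{-1}\zeta\in(\nu+\mathfrak u_+)\cap\big(ww_0\nu+\Ad(\dot w)\mathfrak u_+\big).
\]
Comparing components in $\mathfrak t$, we find $\nu=ww_0\nu$. Since $\nu$ is regular, $w=w_0$. So $\gamma(0)$ and $\gamma(\infty)$ are opposite.
\end{proof}

\section{Schubert calculus and examples}\label{sect:examples}

\subsection{Proof of Corollary~\ref{cor:schubert}}
Let $x$ lie in the intersection. By Lemma~\ref{lem:roots}(b), the polynomial $\Wr_i(x)$ is nonzero and vanishes at $t_a$ to order at least $d_i(w_a)$. Its degree is at most $h_i$, so it is a multiple of $\prod_a(t-t_a)^{d_i(w_a)}$. Theorem~\ref{thm:main} now gives the claims on reality and positivity.

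If $X$ is minuscule, then $K=\{i\}$, and $d_i(w)=\ell(w)$ and $h_i=\dim X$. The map $\Wr_i:X\to\PP^{h_i}$ is then a linear projection without base points, so it is finite. The intersection of the divisors at $t_1,\dotsc,t_{h_i}$ is a fiber of this map. We show that it is reduced by a standard argument; compare \cite{Sot10}.

Suppose that the differential is not surjective at a point $x$ of the fiber. Take real affine coordinates centered at $\Wr_i(x)$, and a real vector $y$ outside the image of the differential. The preimage of $\CC y$ has a branch through $x$. Parametrize it injectively by $c(\sigma)$, with $\Wr_i(c(\sigma))=\sigma^my$. Then $m\geq2$.

A small real perturbation of a polynomial with simple real roots is real-rooted. So $c(\sigma)$ is real whenever $\sigma^m$ is real and small. Taking $\sigma$ real shows that $c(\bar\sigma)=\overline{c(\sigma)}$ for all small $\sigma$. Taking $\sigma$ of argument $\pi/m$ then gives $c(\sigma)=c(\bar\sigma)$, which contradicts injectivity. \qed

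\subsection{Examples and non-examples}
By Theorem~\ref{thm:main}, every point that separates Pl\"ucker positivity from Lusztig positivity has a Wronskian with a nonreal root. We check this on two points from \cite{BBEG}.

\begin{eg}[Type C]
For $n\geq2$, the line spanned by $\mathbf e_1+\mathbf e_{2n}$ is Pl\"ucker nonnegative but not Lusztig nonnegative for $\operatorname{Sp}_{2n}$. Its Wronskian is $1+t^{2n-1}/(2n-1)!$, which has only one real root.
\end{eg}

\begin{eg}[Type D]
Label the eight Pfaffian coordinates on the spinor variety of $D_4$ by their depth in the weight poset, as $p_0,p_1,p_2,p_3,p_3',p_4,p_5,p_6$. Then
\[
\Wr=p_0+p_1t+\frac{p_2}{2}t^2+\frac{p_3+p_3'}{6}t^3+\frac{p_4}{12}t^4+\frac{p_5}{60}t^5+\frac{p_6}{360}t^6.
\]
The counterexample in \cite[\S6.2]{BBEG} depends on parameters $c_1,\dotsc,c_4>0$ and $c_5,c_6<0$. All its Pfaffians are positive, and
\[
p_0=1,\qquad p_1=c_1+c_6,\qquad p_5=c_2c_3c_4c_5c_6,\qquad p_6=c_1c_2c_3c_4c_5c_6.
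\]
Thus $p_1p_5-p_0p_6=c_2c_3c_4c_5c_6^2<0$. If $\Wr$ were real-rooted, Newton's inequalities would give $p_1p_5\geq6\,p_0p_6$. Here real-rootedness supplies an inequality that the signs of the Pfaffians miss.
\end{eg}

\begin{rem}
Theorem~\ref{thm:main} says nothing about points whose Wronskians have nonreal roots, and such points can be totally positive. For minuscule $X$, the real-rooted locus has nonempty interior in $X(\RR)$, by Corollary~\ref{cor:schubert}. For other $X$ it can have smaller dimension. We have proved transversality only for divisor problems on minuscule varieties, and we leave it open for the other problems in Corollary~\ref{cor:schubert}.
\end{rem}

\end{document}
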